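\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\XX{{\mathbb X}}
\def\MM{{\mathcal M}}
\def\GG{{\mathcal G}}
\def\mm{{\mathsf m}}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[Instability of internal gravity waves]{On the instability of internal gravity waves of arbitrary amplitude and profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The inviscid Boussinesq equations with uniform stable stratification have exact plane wave solutions of arbitrary profile. We prove that every periodic wave train and every localized beam in this family is linearly and nonlinearly unstable, whatever its amplitude and direction. The instability persists for small viscosity.
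\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper asks whether a plane internal gravity wave in an ideal fluid can be stable. Since the work of Mied~\cite{Mied} and Drazin~\cite{Drazin} it has been believed that a sinusoidal wave is unstable at every amplitude, even if it is too weak to overturn the stratification. We prove this for the full nonlinear equations. We also prove that neither changing the shape of the wave nor confining it to a beam restores stability.

The Boussinesq equations for the velocity $u$ and the buoyancy fluctuation $b$, in dimension $d=2$ or $3$, are
\begin{align*}
\partial_t u+u\cdot\nabla u+\nabla P=b\,e,\qquad \partial_t b+u\cdot\nabla b+N^2u\cdot e=0,\qquad \nabla\cdot u=0.
\end{align*}
Here $e$ is the upward unit vector and $N>0$ is the buoyancy frequency. Given a direction which is not vertical, we take it as the $x_1$ axis, and choose orthonormal coordinates in which $e=\sin\theta\,e_1+\cos\theta\,e_2$ with $0\le\theta<\pi/2$. Waves that depend only on $x_1$ have frequency $\omega=N\cos\theta$. Measuring $t$, $u$ and $b$ in units of $1/\omega$, $\omega$ and $\omega^2/\cos\theta$, we arrive at
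\begin{align}
\partial_t u+u\cdot\nabla u+\nabla P=b\,g,\qquad \partial_t b+u\cdot\nabla b+u\cdot g=0,\qquad \nabla\cdot u=0, \label{eq:B}
\end{align}
where $g=\tau e_1+e_2$ and $\tau=\tan\theta\ge0$. For any complex profile $A$, the pair $\bar v=(\bar u,\bar b)$ given by
\begin{align}
\bar u=V e_2,\qquad \bar b=\partial_tV,\qquad V(t,x_1)=\re\big(A(x_1)e^{-it}\big) \label{eq:wave}
\end{align}
is an exact solution of \eqref{eq:B}, with $\partial_1P=\tau\bar b$ (see~\cite{TA}). By a \emph{wave} we mean a solution \eqref{eq:wave} with $A\not\equiv0$ of one of two kinds. For a \emph{wave train}, $A$ is smooth, has least period $\ell$ and has mean zero, and we set $\XX=\RR/\ell\ZZ$. For a \emph{beam}, $A\in H^\infty(\RR)=\bigcap_sH^s(\RR)$, and we set $\XX=\RR$. The sinusoidal travelling wave is $A=ae^{ix_1}$, and real profiles give standing waves.

The physical literature on this problem is large. Weak waves lose energy through resonant triads~\cite{DA,Hasselmann}. Sinusoidal waves of finite amplitude have been studied by expansions and by numerical Floquet analysis~\cite{Drazin,GM,Klostermeyer,Mied,SK}. For beams, weakly nonlinear theory indicates that finite width can suppress the instability~\cite{DJOV,KA}, while later Floquet computations and formal asymptotics find growth at fine scales~\cite{FA,OT}. Rigorous results are recent. Bianchini, Maspero and Pasquali~\cite{BMP} proved spectral instability of inviscid sinusoidal waves of small amplitude. Bianchini, Franzoi and Maspero~\cite{BFM} developed this perturbative analysis into a proof of nonlinear instability for the viscous, forced equations. To our knowledge, nonlinear instability without viscosity had not been proved even for small amplitude, and no linear result covered all amplitudes or general beams.

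For transverse perturbations of sinusoidal waves we use the argument of Friedlander, Gancedo, Sun and Vicol~\cite{FGSV} for the singular porous media equation, which builds on Meshalkin and Sinai~\cite{MS}. They linearize about a sinusoidal state and use the transverse frequency as a free parameter. The eigenvalue problem becomes a recurrence, and its characteristic equation is solved by positivity, monotonicity and the intermediate value theorem. No small parameter is involved, which makes the method suitable for waves of arbitrary amplitude.

In Section~\ref{sec:linear} we prove linear instability. We begin with perturbations of a sinusoidal wave that do not depend on $x_2$. They are governed by the even Fourier multiplier of the porous media equation, and the continued fraction method applies directly. It gives a growing mode at every amplitude when $\omega\le 2N/3$. To reach all directions and profiles we turn to perturbations in the plane of the wave, and apply a positivity argument to a Hill equation. This is the short wave equation of~\cite{FV,LH}, whose instability by itself gives no eigenvalues. A trace argument, in the spirit of lower bounds for scattering poles~\cite{SZ}, then produces a growing Floquet mode at every large transverse frequency (Theorem~\ref{thm:linear}).

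In Section~\ref{sec:nonlinear} we prove the main result, Theorem~\ref{thm:nonlinear}. Every wave is nonlinearly unstable on $\RR^2$, on $\RR^3$, and on every two-dimensional torus on which it is periodic. Smooth compactly supported perturbations of size $\eps$ in any $H^s$ reach a fixed size in $L^2$ in a time of order $|\log\eps|$. The proof combines the approximate solutions of Grenier~\cite{Grenier} with approximate eigenvectors, as in~\cite{SS}. We then extend the theorem to small positive viscosity. We do not treat rotation or walls.

The appendix contains the proofs of three abstract results used in Section~\ref{sec:linear}, on continued fractions, on Hill's equation and on traces.

\section{Linear instability of plane waves}\label{sec:linear}

We write $x=x_1$ and
\begin{align*}
G=\partial_x\bar b=V_{tx},\qquad\text{so that}\qquad V_{tt}=-V,\quad G_t=-V_x .
\end{align*}
The linearization of \eqref{eq:B} about \eqref{eq:wave} is
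\begin{align}
\begin{aligned}
&(\partial_t+V\partial_2)u+u_1V_x\,e_2+\nabla P=b\,g,\qquad\nabla\cdot u=0,\\
&(\partial_t+V\partial_2)b+(G+\tau)u_1+u_2=0 .
\end{aligned}\label{eq:lin}
\end{align}
Its coefficients are $2\pi$-periodic in time. A nonzero solution $v=(u,b)$ with $v(t+2\pi)=zv(t)$ is called a Floquet mode with multiplier $z$.

\subsection{Transverse instability of sinusoidal waves}\label{sec:transverse}

\begin{lemma}\label{lem:transverse}
Let $d=3$ and $A=ae^{ix}$ with $a>0$. Assume that
\begin{align}
20\,a^2\tau^2\ge3(3+4\tau^2)(5-4\tau^2). \label{eq:cond}
\end{align}
This holds for every $a$ if $\tau^2\ge5/4$, that is, if $\omega\le2N/3$. Then there are $l,\gamma>0$ such that \eqref{eq:lin} has a smooth Floquet mode with multiplier $-e^{2\pi\gamma}$, which is independent of $x_2$, $4\pi$-periodic in $x_1$ and $2\pi/l$-periodic in $x_3$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:transverse}]
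Note that \eqref{eq:cond} forces $\tau>0$. For fields independent of $x_2$, eliminating the pressure gives
\begin{align}
\partial_tu_1=\tau\,\partial_3^2\Delta^{-1}b, \label{eq:darcy}
\end{align}
and $u_3$ is recovered from incompressibility. The multiplier in \eqref{eq:darcy} is that of Darcy's law. We set
\begin{align*}
u_1=\partial_t\zeta_1,\qquad u_2=\partial_t\zeta_2-V_x\zeta_1,\qquad b=-\zeta_2-(G+\tau)\zeta_1 .
\end{align*}
The equation for $b$ then holds identically, and the equation for $u_2$ becomes $\partial_t^2\zeta_2+\zeta_2=-\tau\zeta_1$. The latter is satisfied by the ansatz
\begin{align*}
(\zeta_1,\zeta_2)=e^{\gamma t}\cos(lx_3)\sum_{n\in\ZZ}c_n\Big(1,\frac{-\tau}{1+\lambda_n^2}\Big)e^{i(n+\frac12)(x-t)},\qquad \lambda_n=\gamma-i(n+\tfrac12).
\end{align*}
Here $|1+\lambda_n^2|\ge|(n+\frac12)^2-1|\ge\frac34$ for all real $\gamma$. Since $G=a\cos(x-t)$, equation \eqref{eq:darcy} turns into the recurrence
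\begin{align}
d_nc_n=c_{n-1}+c_{n+1}, \label{eq:rec}
\end{align}
where, with $\beta=l^{-2}$,
\begin{align*}
d_n(\gamma,\beta)=-\frac{2\lambda_n^2}{a\tau}\Big(p_n+\frac{\tau^2}{1+\lambda_n^2}\Big),\qquad p_n=1+\beta(n+\tfrac12)^2 .
\end{align*}
We have $d_{-1-n}=\overline{d_n}$. It is therefore enough to solve \eqref{eq:rec} for $n\ge0$ with $|c_0|=|c_{-1}|$. Indeed, after multiplication by a phase we have $c_{-1}=\overline{c_0}$, and then $c_{-1-n}=\overline{c_n}$ extends the solution to $\ZZ$. For decaying solutions this condition is the characteristic equation
\begin{align*}
\left|\cfrac{1}{d_0-\cfrac{1}{d_1-\cfrac1{d_2-\cdots}}}\right|=1 .
\end{align*}
We solve it with the following result, proved in Appendix~\ref{app:cf}.

\begin{theorem}\label{thm:cf}
Let $d_n(\gamma,\beta)$, $n\ge0$, be continuous complex functions on $[0,\infty)^2$ which are real when $\gamma=0$. Assume that for some positive $n_0,\gamma_0,\beta_0$:
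\begin{enumerate}
\item[(i)] $|d_n(\gamma,\beta)|\ge3$ whenever $n\ge n_0$ or $\gamma\ge\gamma_0$;
\item[(ii)] $d_n(0,\beta)\ge3$ whenever $n\ge n_0$ or $\beta\ge\beta_0$;
\item[(iii)] $d_0(0,0)\,d_1(0,0)\le1$.
\end{enumerate}
Then for some $\gamma,\beta>0$ there is a nonzero sequence $\{c_n\}_{n\ge-1}$ which solves \eqref{eq:rec} for $n\ge0$, with $|c_0|=|c_{-1}|$ and $|c_n|\le C2^{-n}$.
\end{theorem}

Conditions (i) and (ii) hold because $|\lambda_n^2/(1+\lambda_n^2)|\le7/3$. Moreover
\begin{align*}
d_0(0,0)=\frac{1}{2a\tau}\Big(1+\frac{4\tau^2}3\Big),\qquad d_1(0,0)=\frac{9}{2a\tau}\Big(1-\frac{4\tau^2}5\Big),
\end{align*}
so (iii) is exactly \eqref{eq:cond}. The resulting mode is smooth since the $c_n$ decay exponentially, and it is nonzero since $u_1\neq0$.
\end{proof}

\subsection{Linear instability for all profiles and directions}\label{sec:planar}

We now take $d=2$ and write $y=x_2$.

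\begin{theorem}\label{thm:linear}
For every wave there is a number $\rho>1$, given by \eqref{eq:rho} below, with the following property. For each $r\in(1,\rho)$ there is $k_0$ such that, for all $k\ge k_0$ and $\mu\in\RR$, equation \eqref{eq:lin} has a Floquet mode
\begin{align*}
e^{i(\mu x+ky)}v(t,x),\qquad v(t,\cdot)\in L^2(\XX),
\end{align*}
whose multiplier satisfies $|z|>r$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
\emph{Step 1: the equation at frequency $k$.} The function $y+V_t$ is transported by the wave. We therefore write $(u,b,P)$ as $e^{i(\mu x+ky+kV_t)}$ times functions of $(t,x)$, which we denote by the same letters. Then $\partial_t+V\partial_y$ becomes $\partial_t$, and $\nabla$ becomes $ik(S,1)$, where
\begin{align*}
S=D+G,\qquad D=h(\mu-i\partial_x),\qquad h=1/k .
\end{align*}
The operator $S$ is self-adjoint on $L^2(\XX)$. We set $R_\pm=(S\pm i)^{-1}$.

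Incompressibility reads $u_2=-Su_1$. Hence $w=u_2+iu_1$ satisfies $u_1=-R_-w$, $u_2=SR_-w$ and $\|w\|_{L^2}=\|u\|_{L^2}$. The vorticity is $ik\alpha$, with $\alpha=Su_2-u_1=(S+i)w$. We eliminate the pressure and use $\partial_tS=-V_x$ and $[S,V_x]=-ihV_{xx}$ to get
\begin{align*}
\partial_t\alpha=(S-\tau)b-ihV_{xx}R_-w,\qquad\partial_tb=(G+\tau-S)R_-w .
\end{align*}
Now $\partial_t\alpha=(S+i)\partial_tw-V_xw$ and $R_+V_x=V_xR_++ihR_+V_{xx}R_+$. Thus \eqref{eq:lin} is equivalent to $\partial_t(w,b)=L_h(t)(w,b)$, where
\begin{align}
L_h=\begin{pmatrix}V_xR_++ihR_+V_{xx}(R_+-R_-)&\;1-(\tau+i)R_+\\[2pt]-1+(G+\tau-i)R_-&0\end{pmatrix}. \label{eq:Lh}
\end{align}
This operator is bounded on $L^2(\XX;\CC^2)$ and Lipschitz in $t$, uniformly in $h\le1$ and $\mu$. Let $U_h(t,t')$ be its propagator and let $\MM_h=U_h(2\pi,0)$. We must show that $\MM_h$ has an eigenvalue of modulus larger than $r$.

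A superscript $0$ will denote the same objects for $V=0$. The operator $L_h^0$ is a skew-adjoint function of $D$. Hence $U_h^0(t,0)$ and $\MM_h^0$ are unitary functions of $D$.

\emph{Step 2: the limit system.} In \eqref{eq:Lh} we drop the term with the factor $h$ and replace $D$ by a real number $\sigma$, so that $S$ becomes $s=\sigma+G(t,x)$. For each $(x,\sigma)$ this gives a system of two ordinary differential equations. Let $\mm(x,\sigma)$ be its period matrix, and let $\mm_0(\sigma)$ be the unitary period matrix for $V=0$. In the variables $\alpha=(s+i)w$ and $b$ the system is
\begin{align}
\alpha'=(s-\tau)b,\qquad b'=\frac{\tau-\sigma}{1+s^2}\,\alpha . \label{eq:limit}
\end{align}
It is real and traceless, so $\mm$ is conjugate to a matrix in $SL_2(\RR)$. In particular
\begin{align}
\tr\mm^n\ge-2\qquad\text{for all even }n. \label{eq:even}
\end{align}
After a shift of time, $s=\sigma+a\cos t$ with $a=|A'(x)|$. For $\sigma\ne\tau$, the system \eqref{eq:limit} is equivalent to the Hill equation
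\begin{align}
\big((1+s^2)b'\big)'+(\sigma-\tau)(s-\tau)b=0,\qquad s=\sigma+a\cos t . \label{eq:hill}
\end{align}
The next result takes the place of Theorem~\ref{thm:cf}. It is proved in Appendix~\ref{app:hill}.

\begin{theorem}\label{thm:hill}
For every $\tau\ge0$ and $a>0$ there is $\sigma>\tau$ such that the period matrix of \eqref{eq:hill} has trace less than $-2$.
\end{theorem}

Since $A'\not\equiv0$, it follows that
\begin{align}
\rho:=\sup_{x,\sigma}\big(\text{spectral radius of }\mm(x,\sigma)\big)>1 . \label{eq:rho}
\end{align}

\emph{Step 3: traces.} Fix $r\in(1,\rho)$. Suppose, for contradiction, that along some sequence $h\to0$, with $\mu=\mu_h$, the operator $\MM_h$ has no eigenvalue of modulus larger than $r$. All limits below are taken along this sequence.

We call a finite sum $\sum\varphi_j(x)g_j(D)$ \emph{elementary} if $\varphi_j\in W^{1,\infty}(\XX)$ and each $g_j$ is a constant plus a function in $C_c^\infty(\RR)$. Its symbol is $\sum\varphi_j(x)g_j(\sigma)$. We say that a bounded family $Z_h$ \emph{has symbol} $\mathsf z(x,\sigma)$ if for every $\eta>0$ there is an elementary $E_h$, with symbol $\mathsf e$, such that
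\begin{align*}
\limsup_{h\to0}\|Z_h-E_h\|+\sup|\mathsf z-\mathsf e|\le\eta .
\end{align*}
Matrices are treated entry by entry. We write $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm. The following standard semiclassical facts are proved in Appendix~\ref{app:trace}.

\begin{lemma}\label{lem:trace}
{\rm(a)} Sums and products of families with symbols have the corresponding sums and products as symbols. The operators $R_\pm$ have symbols $(s\pm i)^{-1}$, and $U_h(t,t')$ has as symbol the propagator of the limit system for $(w,b)$.

{\rm(b)} Let $f_1,f_2\in H^1(\XX)$, let $\chi_1,\chi_2$ be continuous with $|\chi_j(\sigma)|\le|\sigma+i|^{-1}$, and let $Z_1,Z_2$ have symbols $\mathsf z_1,\mathsf z_2$. Then $\|f_j\chi_j(D)\|_{HS}\le Ch^{-1/2}\|f_j\|_{L^2}$, and
\begin{align*}
2\pi h\,\tr\big(Z_1f_1\chi_1(D)\,Z_2f_2\chi_2(D)\big)\to\int_{\XX}\int_\RR\mathsf z_1f_1\chi_1\,\mathsf z_2f_2\chi_2\,d\sigma\,dx .
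\end{align*}
\end{lemma}

Let $K=\MM_h-\MM_h^0$ and $\kappa=\mm-\mm_0$. Duhamel's formula gives
\begin{align}
K=\int_0^{2\pi}U_h(2\pi,t)\,\big(L_h(t)-L_h^0\big)\,U_h^0(t,0)\,dt , \label{eq:K}
\end{align}
and $\kappa$ is given by the same formula for the symbols. By the identity $R_\pm=R_\pm^0-R_\pm GR_\pm^0$, each entry of $L_h-L_h^0$ is a finite sum of terms $ZfR_\pm^0$, where $Z$ has a symbol and $f\in\{G,V_x,V_{xx}\}\subset H^1(\XX)$. So each entry of the integrand in \eqref{eq:K} is a finite sum of terms $Zf\chi(D)$ as in Lemma~\ref{lem:trace}(b), with bounds uniform in $t$. Therefore
\begin{align}
\|K\|_{HS}^2\le C/h,\qquad\kappa\in L^2\cap L^\infty(\XX\times\RR). \label{eq:HS}
\end{align}

Let $W$ be a finite product of factors $\MM_h^0$ and $K$ in which $K$ occurs at least twice. By cyclicity $\tr W=\tr(Z_1KZ_2K)$, where $Z_1,Z_2$ have symbols. We insert \eqref{eq:K} twice, and apply Lemma~\ref{lem:trace}(b) and dominated convergence in the two time variables. This yields
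\begin{align}
2\pi h\,\tr W(\MM_h^0,K)\to\iint\tr W(\mm_0,\kappa)\,d\sigma\,dx . \label{eq:words}
\end{align}

\emph{Step 4: the characteristic function.} For $|\zeta|<1$ define
\begin{align*}
\Phi_h(\zeta)={\det}_2\big(I-Q(\zeta)\big),\qquad Q(\zeta)=\zeta K(I-\zeta\MM_h^0)^{-1}.
\end{align*}
We use the following properties of the regularized determinant~\cite[Chapter 9]{Simon}. The function $\Phi_h$ is analytic, and it vanishes exactly where $I-Q$ has a kernel. It satisfies $|\Phi_h|\le\exp(\frac12\|Q\|_{HS}^2)$, and for small $\zeta$
\begin{align}
\log\Phi_h=-\sum_{j\ge2}\frac1j\tr Q^j . \label{eq:logdet}
\end{align}
Since $I-\zeta\MM_h=(I-Q)(I-\zeta\MM_h^0)$, our assumption implies that $\Phi_h$ has no zero in the disc $|\zeta|<1/r$. In this disc $2\pi h\log\Phi_h$ is analytic and vanishes at the origin. By \eqref{eq:HS}, its real part is at most a constant $C$ independent of $h$. By Carath\'eodory's inequality, its $n$-th Taylor coefficient has modulus at most $2Cr^n$.

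By \eqref{eq:logdet}, this coefficient is a fixed linear combination of the quantities on the left of \eqref{eq:words}. Its limit is thus the integral of the $n$-th Taylor coefficient of the same expression for $2\times2$ matrices, namely
\begin{align*}
\log\det(I-\zeta\mm)-\log\det(I-\zeta\mm_0)+\tr\big(\zeta\kappa(I-\zeta\mm_0)^{-1}\big).
\end{align*}
We conclude that for every $n\ge2$
\begin{align}
\Big|\iint F_n\,d\sigma\,dx\Big|\le2Cn\,r^n,\qquad F_n=\tr\mm^n-\tr\mm_0^n-n\tr(\kappa\,\mm_0^{n-1}). \label{eq:upper}
\end{align}

We now bound the integral from below for even $n$. Let $E=\{|\kappa|>r-1\}$, where $|\cdot|$ is the operator norm. This set has finite measure by \eqref{eq:HS}. Outside $E$, expanding $(\mm_0+\kappa)^n$ gives
\begin{align*}
|F_n|\le2\sum_{j\ge2}\binom nj|\kappa|^j\le n^2r^n|\kappa|^2 .
\end{align*}
On $E$ we have $\re F_n\ge\tr\mm^n-Cn$. Choose $r_1\in(r,\rho)$. The set where $\mm$ has spectral radius larger than $r_1$ is open, nonempty and contained in $E$. On this set the eigenvalues of $\mm$ are real, so $\tr\mm^n\ge r_1^n$. Using \eqref{eq:even} on the rest of $E$, we obtain
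\begin{align*}
\re\iint F_n\,d\sigma\,dx\ge c\,r_1^n-Cn^2r^n
\end{align*}
with $c>0$. For large even $n$ this contradicts \eqref{eq:upper}.
\end{proof}

\section{Nonlinear instability of plane waves}\label{sec:nonlinear}

Let $\Omega$ be $\RR^d$, or a flat torus on which the wave is periodic. The sides of the torus need not be parallel to the axes. Let $\Pi$ act on $v=(u,b)$ as the Leray projector on $u$ and as the identity on $b$, and let $\GG v=(bg,-u\cdot g)$. The operator $\GG$ is skew-symmetric. The field $\bar v+v$ solves \eqref{eq:B} if and only if $v=\Pi v$ solves
\begin{align}
\partial_tv=L(t)v-\Pi(u\cdot\nabla v),\qquad L(t)v=\Pi\big(\GG v-V\partial_2v-u_1\partial_1\bar v\big). \label{eq:pert}
\end{align}
All derivatives of $\bar v$ are bounded. By the classical energy method~\cite[Chapter 3]{MB}, data in $H^\infty(\Omega)$ give a unique local solution of \eqref{eq:pert} in $H^\infty(\Omega)$, which continues as long as its $H^3$ norm is bounded.

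\subsection{Nonlinear instability in $L^2$ for the inviscid equations}

\begin{definition}\label{def:unstable}
A wave is nonlinearly unstable on $\Omega$ if there are $\delta,\gamma>0$ and constants $C_s$ with the following property. For all integers $s,n\ge1$ there is a solution $v\in C([0,2\pi n];H^\infty)$ of \eqref{eq:pert}, with $v(0)\in C_c^\infty(\Omega)$, such that
\begin{align*}
\|v(0)\|_{H^s}\le C_se^{-2\pi\gamma n},\qquad\|v(2\pi n)\|_{L^2}\ge\delta .
\end{align*}
On a torus we require in addition that $v(2\pi n)$ be at $L^2$ distance at least $\delta$ from every field that depends only on $x_1$.
\end{definition}

The last requirement excludes a mere change in the phase or profile of the wave. Note that $\delta$ does not depend on $s$. Our main result is the following.

\begin{theorem}\label{thm:nonlinear}
Every wave train and every beam is nonlinearly unstable on $\RR^2$ and on $\RR^3$. Every wave train is nonlinearly unstable on each two-dimensional torus on which it is periodic.

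Under \eqref{eq:cond}, the sinusoidal wave is also nonlinearly unstable within the class of solutions independent of $x_2$, on the torus with periods $4\pi$, $2\pi$ and $2\pi/l$, where $l$ is given by Lemma~\ref{lem:transverse}.
\end{theorem}

The modes found in Section~\ref{sec:linear} need not be the fastest growing ones, and on $\RR^d$ they have infinite energy. We shall work instead with approximate eigenvectors of nearly maximal growth. These can be taken smooth, because at bounded transverse frequency the period map is the identity plus a smoothing operator.

Write $\xi=(\xi_1,\xi')$ for the Fourier variable and $\nabla'=(\partial_2,\dots,\partial_d)$. Let $X_M$ be the space of complex fields $v=\Pi v\in L^2(\Omega)$ whose Fourier transform is supported in $|\xi'|\le M$. For the last assertion of Theorem~\ref{thm:nonlinear} we also require $\partial_2v=0$ throughout. The operator $L(t)$ is bounded on $X_M\cap H^m$ for every $m$. Let $U(t,t')$ be its propagator, let $\MM=U(2\pi,0)$, and let $\rho_M$ be the spectral radius of $\MM$ on $X_M$. Solutions of the linear equation obey
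\begin{align}
\frac d{dt}\|v\|_{L^2}\le\|\partial_1\bar v\|_{L^\infty}\|u_1\|_{L^2}, \label{eq:L2}
\end{align}
so that $\rho_*=\sup_M\rho_M$ is finite.

\begin{proposition}\label{prop:radius}
In each of the cases of Theorem~\ref{thm:nonlinear} we have $\rho_*>1$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:radius}]
On a two-dimensional torus, the dual lattice contains $(2\pi/\ell,0)$ and points $(\mu,k)$ with $k$ arbitrarily large. Theorem~\ref{thm:linear} then gives an eigenvalue of $\MM$ outside the unit disc. In the transverse case we use Lemma~\ref{lem:transverse}.

Let $\Omega=\RR^d$. Take a mode from Theorem~\ref{thm:linear} with $\mu=0$, multiplier $z$ and initial value $e^{i\xi^0\cdot x}v^0(x_1)$, where $\xi^0=ke_2$. If $d=3$ we set $u_3=0$. On fields $e^{i\xi\cdot x}v(x_1)$ with $v\in L^2(\XX)$, the operators $\Pi$ and $L(t)$ act as bounded operators $\Pi_\xi$ and $L_\xi(t)$. They are norm continuous in $\xi$ near $\xi^0$, since the symbol of $\Pi$ is Lipschitz on $|\xi'|\ge k/2$. Hence the corresponding period maps satisfy
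\begin{align}
(\MM_\xi-z)\Pi_\xi v^0\to0\quad\text{and}\quad\Pi_\xi v^0\to v^0\qquad\text{as }\xi\to\xi^0. \label{eq:cont}
\end{align}
Consider the packets $\int_{|\xi-\xi^0|<\eta}e^{i\xi\cdot x}\Pi_\xi v^0\,d\xi$. The integral is over $\RR^d$ for a wave train and over $\{\xi_1=0\}$ for a beam. By Plancherel's theorem and \eqref{eq:cont}, the normalized packets are approximate eigenvectors of $\MM$ in $X_{k+1}$ as $\eta\to0$. Thus $\rho_{k+1}\ge|z|>1$.
\end{proof}

\begin{proposition}\label{prop:smooth}
For all $M$ and all integers $m\ge0$, the operator $\MM-I$ is bounded from $X_M\cap H^m$ to $X_M\cap H^{m+1}$. If $e^{2\pi\Lambda}>\rho_*$, then for $v\in X_M\cap H^m$ and $t\ge t'\ge0$
\begin{align}
\|U(t,t')v\|_{H^m}\le C_{m,M,\Lambda}\,e^{\Lambda(t-t')}\|v\|_{H^m}. \label{eq:growth}
\end{align}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
Let $v$ solve \eqref{eq:lin} in $X_M$ with $\|v(0)\|_{H^m}=1$. On $[0,2\pi]$ both $v$ and $\nabla P$ are bounded in $H^m$, and their transverse frequencies are at most $M$. We have $\partial_1u_1=-\nabla'\cdot(u_2,\dots,u_d)$ and $\partial_1\nabla'P=\nabla'\partial_1P$. Hence $u_1$ and $\nabla'P$ are bounded in $H^{m+1}$. By \eqref{eq:lin}, the other components satisfy
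\begin{align*}
(\partial_t+V\partial_2)(u_2,u_3,b)=(b,0,-u_2)+F
\end{align*}
with $F$ bounded in $H^{m+1}$, where $u_3$ is omitted if $d=2$. For $F=0$ the solution operator is a rotation of $(u_2,b)$ by the angle $t$, composed with a shift of $x_2$ by $\int_0^tV\,dt'$. It is bounded on $H^{m+1}$, and it equals the identity at $t=2\pi$. Duhamel's formula proves the first claim.

The definition of $\rho_*$ gives $\|\MM^n\|\le Ce^{2\pi\Lambda n}$ on $X_M$. Since $\Lambda>0$, the identity $\MM^n=I+(\MM-I)\sum_{j<n}\MM^j$ extends this bound to $X_M\cap H^m$, by induction on $m$. Periodicity in time then gives \eqref{eq:growth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonlinear}]
By Proposition~\ref{prop:radius} we may fix $M$ and $\Lambda$ such that $1<\rho_*<e^{2\pi\Lambda}<\rho_M^2$. Write $\rho_M=e^{2\pi\gamma}$, so that $0<\Lambda<2\gamma$. Let $C_0$ be the constant in \eqref{eq:energy} below, which depends only on the wave and on $\Omega$. Fix an integer $J\ge1$ with $(J+1)\gamma>3C_0$, and let $m=J+3$. We may assume $s\ge m$. Constants denoted by $C$ do not depend on $s$ or $n$. We set $t_n=2\pi n$.

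\emph{The linear solution.} A point $z$ of the spectrum of $\MM$ on $X_M$ with $|z|=\rho_M$ lies on the boundary of the spectrum. Hence there are unit vectors $\phi_i\in X_M$ with $(\MM-z)\phi_i\to0$. On a torus we may take them orthogonal to the fields that depend only on $x_1$. Indeed, these fields and their orthogonal complement are both invariant. For such a field $u_1$ equals its mean, and the mean of $v$ evolves by $\GG$. So the growth is at most linear, by \eqref{eq:L2}.

Put $\psi_i=(z-1)^{-s}(\MM-I)^s\phi_i$. Then $\psi_i-\phi_i\to0$ in $L^2$, and
\begin{align*}
\psi_i=(z-1)^{-m}(\MM-I)^m(\phi_i+o(1)),
\end{align*}
where $o(1)$ tends to zero in $L^2$. Proposition~\ref{prop:smooth} gives
\begin{align*}
\|\psi_i\|_{H^s}\le C_s,\qquad\limsup_i\|\psi_i\|_{H^m}\le C,\qquad\|(\MM-z)\psi_i\|_{H^s}\to0 .
\end{align*}
In particular $\MM^j\psi_i-z^j\psi_i\to0$ in $H^s$ for each $j$. Given $n$, take $i$ large, and let $v^1(t)$ be the real or the imaginary part of $z^{-n}U(t,0)\psi_i$, whichever is larger in $L^2$ at $t_n$. Then for $0\le t\le t_n$
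\begin{align}
\|v^1(0)\|_{H^s}\le C_se^{-\gamma t_n},\qquad\|v^1(t)\|_{H^m}\le Ce^{\gamma(t-t_n)},\qquad\|v^1(t_n)\|_{L^2}\ge\tfrac12 . \label{eq:v1}
\end{align}

\emph{The approximate solution.} For $2\le j\le J$ define $v^j=(u^j,b^j)$ by
\begin{align*}
\partial_tv^j=L(t)v^j-\sum_{i=1}^{j-1}\Pi(u^i\cdot\nabla v^{j-i}),\qquad v^j(0)=0 .
\end{align*}
Transverse frequencies add under multiplication, so $v^j\in X_{jM}$. Since $j\gamma>\Lambda$, Duhamel's formula and \eqref{eq:growth} give by induction
\begin{align*}
\|v^j(t)\|_{H^{m+1-j}}\le Ce^{j\gamma(t-t_n)},\qquad0\le t\le t_n .
\end{align*}
For $\eps_0\in(0,1)$ let $v^{\rm app}=\sum_{j=1}^J\eps_0^jv^j$ and $\eps(t)=\eps_0e^{\gamma(t-t_n)}$. Then $\|v^{\rm app}\|_{H^4}\le C\eps(t)$, and $v^{\rm app}$ solves \eqref{eq:pert} up to an error whose $H^3$ norm is at most $C\eps(t)^{J+1}$.

\emph{The exact solution.} By density, choose $v(0)=\Pi v(0)\in C_c^\infty(\Omega)$ within distance $\eps(0)^{J+1}$ of $v^{\rm app}(0)$ in $H^s$. Let $v$ solve \eqref{eq:pert}, and let $\tilde v=v-v^{\rm app}$. Up to the error above, $\tilde v=(\tilde u,\tilde b)$ solves
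\begin{align*}
\partial_t\tilde v+\Pi\big((\bar u+u^{\rm app}+\tilde u)\cdot\nabla\tilde v+\tilde u\cdot\nabla(\bar v+v^{\rm app})-\GG\tilde v\big)=0 .
\end{align*}
The usual $H^3$ energy estimate gives
\begin{align}
\frac d{dt}\|\tilde v\|_{H^3}\le C_0\big(1+\|v^{\rm app}\|_{H^4}+\|\tilde v\|_{H^3}\big)\|\tilde v\|_{H^3}+C\eps(t)^{J+1}. \label{eq:energy}
\end{align}
Take $\eps_0$ so small that $\|v^{\rm app}\|_{H^4}\le1$. As long as $\|\tilde v\|_{H^3}\le1$, Gr\"onwall's inequality and the choice of $J$ yield $\|\tilde v\|_{H^3}\le C\eps(t)^{J+1}$. This is less than $1/2$ if $\eps_0$ is small. Hence $v$ exists on $[0,t_n]$, and
\begin{align*}
\|v(t_n)-\eps_0v^1(t_n)\|_{L^2}\le C\eps_0^2\le\eps_0/4
\end{align*}
after a last reduction of $\eps_0$. None of these conditions on $\eps_0$ involves $s$ or $n$. On a torus, $v^1(t_n)$ is orthogonal to the fields that depend only on $x_1$. By \eqref{eq:v1}, Definition~\ref{def:unstable} holds with $\delta=\eps_0/4$.
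\end{proof}

\subsection{Nonlinear instability for small viscosity}

We add $\nu\Delta(u,b)$ to the right side of \eqref{eq:B}, together with the force $-\nu\Delta\bar v$ which maintains the wave. The perturbation then solves \eqref{eq:pert} with $L(t)+\nu\Delta$ in place of $L(t)$.

\begin{theorem}\label{thm:viscous}
Fix a wave, and let $\Omega$ be $\RR^2$, $\RR^3$, or a two-dimensional torus on which it is periodic. There is $\nu_0>0$ such that the wave is nonlinearly unstable on $\Omega$ for every $\nu\in(0,\nu_0)$. The constants in Definition~\ref{def:unstable} may depend on $\nu$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:viscous}]
We first show that an unstable multiplier survives, by a compactness argument of the kind used in~\cite{ShF}. Fix $(\mu,k)$ and a multiplier $z_0$, $|z_0|>1$, as in the proof of Proposition~\ref{prop:radius}. We work in the space of divergence-free fields $e^{i(\mu x+ky)}v(x)$ with $v\in L^2(\XX)$. There $B(t)v=-\Pi(u_1\partial_1\bar v)$ is compact, because $u_1$ is bounded in $H^1(\XX)$ and, for a beam, $\partial_1\bar v$ vanishes at infinity.

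Let $U_\nu$ and $W_\nu$ be the propagators of $L+\nu\Delta$ and $L-B+\nu\Delta$. The operators $W_\nu$ are contractions, and
\begin{align*}
U_\nu(2\pi,0)=W_\nu(2\pi,0)+K_\nu,\qquad K_\nu=\int_0^{2\pi}U_\nu(2\pi,t)B(t)W_\nu(t,0)\,dt .
\end{align*}
As $\nu\to0$, the operators $U_\nu$, $W_\nu$ and $W_\nu^*$ converge strongly, since they are uniformly bounded and the error is $O(\nu)$ on $H^2$ data. Since $B$ is compact, $K_\nu\to K_0$ in norm. It follows that
\begin{align*}
Y_\nu(z)=I-\big(z-W_\nu(2\pi,0)\big)^{-1}K_\nu
\end{align*}
converges to $Y_0(z)$ in norm, locally uniformly in $|z|>1$. By the analytic Fredholm theorem, $Y_0$ is invertible on a small circle about $z_0$. Suppose that $Y_\nu$ were invertible in the enclosed disc for a sequence $\nu\to0$. The maximum principle would bound $Y_\nu(z_0)^{-1}$ uniformly, and $Y_0(z_0)$ would be invertible, which is false. So for all small $\nu$ there is a Floquet mode with $|z|>1$.

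This mode is smooth by parabolic regularity, so \eqref{eq:cont} follows from Duhamel's formula. Hence Proposition~\ref{prop:radius} holds. The period map $\MM$ is now itself bounded from $H^m$ to $H^{m+1}$, which gives \eqref{eq:growth}. The proof of Theorem~\ref{thm:nonlinear} then applies with $\psi_i=z^{-s}\MM^s\phi_i$, because the viscous term has a favorable sign in \eqref{eq:L2} and \eqref{eq:energy}.
\end{proof}

\appendix

\section{Proofs of the abstract results}

\subsection{Continued fractions}\label{app:cf}

\begin{proof}[Proof of Theorem~\ref{thm:cf}]
If $|d|\ge3$, the map $f\mapsto1/(d-f)$ sends the disc $|f|\le1/2$ into itself, with Lipschitz constant at most $4/25$. By (i), for $n\ge n_0$ the continued fraction
\begin{align*}
f_n=\cfrac1{d_n-\cfrac1{d_{n+1}-\cdots}}
\end{align*}
converges uniformly to a continuous function of $(\gamma,\beta)$. It satisfies $|f_n|\le1/2$ and $f_n=1/(d_n-f_{n+1})$. Set $c_{n_0-1}=1$ and $c_n=f_nc_{n-1}$ for $n\ge n_0$, and define $c_{n_0-2},\dots,c_{-1}$ by \eqref{eq:rec}. This gives a solution of \eqref{eq:rec} for $n\ge0$ which is continuous in $(\gamma,\beta)$ and is $O(2^{-n})$. No two consecutive terms vanish.

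Let $\gamma=0$, so that the $c_n$ are real. By (ii), $c_n>0$ for $n\ge n_0-1$. If $\beta\ge\beta_0$, then all the ratios $c_n/c_{n-1}$ lie in $(0,1/2]$, so every $c_n$ is positive.

Suppose that all the $c_n$ are nonnegative for some $\beta$. Then $c_n>0$ for $n\ge0$, since a zero term would force both of its neighbors to vanish. Thus $d_0c_0\ge c_1>0$ and $d_1c_1>c_0>0$, which gives $d_0d_1>1$. By (iii), some $c_n$ must therefore be negative at $\beta=0$.

Let $\beta_*\in(0,\beta_0]$ be the supremum of those $\beta$ for which $\min_{n<n_0}c_n(0,\beta)<0$. At $\beta_*$ this minimum is zero. By the previous paragraph,
\begin{align*}
c_{-1}(0,\beta_*)=0<c_0(0,\beta_*).
\end{align*}
On the other hand, (i) gives $0<|c_0|\le\frac12|c_{-1}|$ at $(\gamma_0,\beta_*)$. By the intermediate value theorem, $|c_0|=|c_{-1}|$ at $(\gamma,\beta_*)$ for some $\gamma\in(0,\gamma_0)$.
\end{proof}

\subsection{Hill's equation}\label{app:hill}

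As in Appendix~\ref{app:cf}, we use a reflection to halve the problem, and move the parameter until a positive solution first touches zero. It then remains to exclude the coexistence of even and odd antiperiodic solutions (see~\cite{MW} for this classical question). We do so with a monotonicity identity of Sonin--P\'olya type.

\begin{proof}[Proof of Theorem~\ref{thm:hill}]
Write \eqref{eq:hill} as $(py')'+qy=0$, with $p=1+s^2$ and $q=(\sigma-\tau)(s-\tau)$. Let $y_1$ and $y_2$ be the solutions for which $(y,py')$ equals $(1,0)$ and $(0,1)$ at $t=0$. The coefficients are even, so $y_1$ is even and $y_2$ is odd. Computing the period matrix from $-\pi$ to $\pi$, and using $p(y_1y_2'-y_1'y_2)=1$, we find that its trace is
\begin{align}
2p\,(y_1y_2'+y_1'y_2)\big|_{t=\pi}=-2+4\,p(\pi)\,y_1(\pi)\,y_2'(\pi). \label{eq:disc}
\end{align}

For $\sigma=\tau$ we have $y_1\equiv1$. As $\sigma\to\infty$ we have $p'/p\to0$ and $q/p\to1$ uniformly, so $y_1\to\cos t$. Hence
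\begin{align*}
\sigma_*=\inf\Big\{\sigma>\tau:\ \min_{[0,\pi]}y_1<0\Big\}\in(\tau,\infty).
\end{align*}
At $\sigma_*$ the minimum is zero. The zeros of $y_1$ are simple, so at $\sigma_*$ we have $y_1>0$ on $[0,\pi)$, $y_1(\pi)=0$ and $y_1'(\pi)<0$.

We claim that at $\sigma_*$ we have $y_2'>0$ on $[0,\pi]$. If not, let $t_0\in(0,\pi]$ be the first zero of $y_2'$. Then $y_2>0$ on $(0,t_0]$ and $(py_2')'(t_0)\le0$. The equation gives $q(t_0)\ge0$, that is, $s(t_0)\ge\tau$. Now $s$ is strictly decreasing on $[0,\pi]$, and $(1+s^2)(s-\tau)$ has positive derivative in $s$ for $s\ge\tau\ge0$. Therefore $(pq)'<0$ on $(0,t_0)$. The function
\begin{align*}
H=p^2y_1'y_2'+pq\,y_1y_2
\end{align*}
satisfies $H(0)=0$ and $H'=(pq)'y_1y_2<0$ on $(0,t_0)$. But $H(t_0)=(pq\,y_1y_2)(t_0)\ge0$. This contradiction proves the claim.

Finally, take $\sigma_j\downarrow\sigma_*$ for which $\min_{[0,\pi]}y_1<0$. The solutions converge in $C^1$. So there is $\eta>0$ such that, for large $j$, the function $y_1$ is positive on $[0,\pi-\eta]$ and decreasing on $[\pi-\eta,\pi]$. Its negative minimum is thus $y_1(\pi)$. Also $y_2'(\pi)>0$ for large $j$. By \eqref{eq:disc}, the trace is less than $-2$.
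\end{proof}

\subsection{Traces}\label{app:trace}

\begin{proof}[Proof of Lemma~\ref{lem:trace}]
Up to a phase, $e^{i\eta D}$ is translation by $h\eta$. Hence for $g\in C_c^\infty(\RR)$
\begin{align}
[g(D),f]=\frac1{2\pi}\int_\RR\hat g(\eta)\,\big(f(\cdot+h\eta)-f\big)\,e^{i\eta D}\,d\eta . \label{eq:comm}
\end{align}

(a) For Lipschitz $f$, the commutator \eqref{eq:comm} has norm $O(h)$. This proves the product rule for elementary families, and the general case follows by approximation. By definition, having a symbol is preserved under limits which are uniform in $h$ for the operators and uniform in $(x,\sigma)$ for the symbols. In particular $(D\pm i\lambda)^{-1}$ has symbol $(\sigma\pm i\lambda)^{-1}$ for $\lambda>0$. For $\lambda>1+\|G\|_{L^\infty}$, the series
\begin{align*}
(S\pm i\lambda)^{-1}=\sum_{j\ge0}\big(-(D\pm i\lambda)^{-1}G\big)^j(D\pm i\lambda)^{-1},\qquad R_\pm=\sum_{j\ge0}\big(\pm i(\lambda-1)\big)^j(S\pm i\lambda)^{-j-1}
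\end{align*}
converge in this sense. This gives the symbols of $R_\pm$ and of $L_h(t)$. The Dyson series for $U_h$, and the Riemann sums for each of its terms, converge in the same sense.

(b) On the line, $2\pi h\|f\chi(D)\|_{HS}^2=\|f\|_{L^2}^2\|\chi\|_{L^2}^2$. On the circle, $\|\chi\|_{L^2}^2$ is replaced by a Riemann sum of mesh $2\pi h/\ell$. If $\chi$ is continuous and $O(|\sigma+i|^{-1})$, these sums are bounded and converge to the integral, uniformly in $\mu$. This proves the Hilbert--Schmidt bound.

The trace in question is at most $\|Z_1\|\|Z_2\|\|f_1\chi_1(D)\|_{HS}\|f_2\chi_2(D)\|_{HS}$ in modulus. By approximation and linearity, we may therefore assume that $Z_j=\varphi_jg_j(D)$ and $\chi_j\in C_c^\infty$. By \eqref{eq:comm},
\begin{align*}
\|[g_j(D),f_j]\chi_j(D)\|_{HS}\le Ch^{1/2}\|f_j'\|_{L^2}.
\end{align*}
So we may replace $Z_jf_j\chi_j(D)$ by $F_j\Gamma_j(D)$, where $F_j=\varphi_jf_j$ and $\Gamma_j=g_j\chi_j$. On the line, computing the trace in Fourier variables gives
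\begin{align*}
2\pi h\,\tr\big(F_1\Gamma_1(D)F_2\Gamma_2(D)\big)=\frac1{2\pi}\int_\RR\hat F_1(-\eta)\hat F_2(\eta)\int_\RR\Gamma_1(\sigma+h\eta)\Gamma_2(\sigma)\,d\sigma\,d\eta .
\end{align*}
By dominated convergence this tends to $\int F_1F_2\,dx\int\Gamma_1\Gamma_2\,d\sigma$. On the circle the outer integral becomes a sum over Fourier coefficients and the inner one a Riemann sum, and the limit is the same.
\end{proof}

\end{document}
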